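\documentclass[11pt]{article}
\usepackage{amssymb, amsthm, amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}\newtheorem{df}[thm]{Definition}
\theoremstyle{definition}\newtheorem{exm}[thm]{Example}

\renewcommand{\phi}{\varphi}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}

\title{Property (T) for topological full groups \\
of minimal subshifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
For a minimal subshift over $\Z$, the commutator subgroup of the
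topological full group is finitely generated, simple and amenable.
We show that over other groups it can have Kazhdan's property (T).
Let $\Gamma$ be an infinite linear or hyperbolic group with property (T),
for instance $\SL(3,\Z)$. Then every minimal action of $\Gamma$ on a compact
metrizable space is a factor of a free minimal subshift for which
this commutator subgroup is an infinite simple group with property (T).
The property survives the product with any free minimal subshift over a
finitely generated group. Hence every countable group embeds in a group
of this kind.
\end{abstract}

\section{Introduction}
Topological full groups entered dynamics as invariants:
Giordano, Putnam and Skau \cite{GPS} recovered a minimal homeomorphism
$\phi$ of the Cantor set, up to flip conjugacy, from the group $[[\phi]]$.
Matui \cite{M1} began to study them as groups. He proved that the commutator
subgroup $D([[\phi]])$ is simple, and that it is finitely generated exactly
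when $\phi$ is a subshift. These theorems have been extended to actions of
other groups and to \'etale groupoids \cite{M2,N1}, and the construction
has become a main source of finitely generated simple groups.
It produced the first infinite ones that are amenable \cite{JM}, and the first
of intermediate growth \cite{N2}. For a recent instance of its
flexibility, see \cite{BT}.

This paper concerns the opposite extreme from amenability,
Kazhdan's property (T). Topological full groups need not be amenable,
even for actions of $\Z^2$ \cite{EM}, but the familiar non-amenable
examples fail to have property (T). When the acting group is amenable,
the F\o lner sets in an orbit rule it out. Thompson's group $V$ and the groups
of one-sided shifts of finite type have the Haagerup property \cite{F,M2}.
Infinite simple groups with property (T) have come from other sources,
such as quotients of hyperbolic groups \cite{G} and Kac--Moody groups
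\cite{CR}. We know of no earlier example among topological full groups
or their commutator subgroups.

Our main result (Theorem \ref{main}) says that such examples are plentiful,
and that they occur for free minimal subshifts, the setting closest to \cite{M1}.
\begin{quote}
\emph{Let $\Gamma$ be a group with property (T) which has an infinite linear
quotient or an action of general type on a hyperbolic space. Then every
minimal action of $\Gamma$ on a compact metrizable space is a factor of a free
minimal subshift $X$ such that $D([[\Gamma,X]])$ is an infinite simple group
with property (T).}
\end{quote}
There are two difficulties. An element of the full group may use arbitrarily
many elements of $\Gamma$, and it may use them on arbitrarily complicated
clopen sets. We overcome the first by a spectral gap estimate on a large number
of parallel copies of $X$. We overcome the second by constructing
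a subshift which stores, in its own coordinates, the value of every Boolean
expression in those coordinates.

Several ideas are borrowed. Proving property (T) from angles between
spaces of fixed vectors goes back to \cite{DJ,EJ}, and we use the method
through an inequality from \cite{FNW}. Transferring the property by bounded
generation is due to Shalom \cite{Sh}. Groups that permute the rows and
columns of an array are central to Kassabov's expanding generators for the
symmetric groups \cite{K}. That a non-amenable group can hold a large action
inside a small subshift is the theme of \cite{Se}, and our way of forcing pure
infiniteness follows \cite{RS}. Obtaining intersections of clopen sets from
commutators is the device of \cite[Section 5]{M1}.

The sections are arranged as follows. Section 2 fixes notation and
lists the results we quote. Section 3 proves the spectral gap and derives a
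criterion for property (T). Section 4 constructs subshifts that
satisfy the criterion and proves the main theorem. In Section 5 we multiply such
a subshift by an arbitrary free minimal system $Y$ over a finitely generated group,
and show that property (T) persists if and only if $Y$ is a subshift.
In particular the acting group need not have property (T).
Section 6 gives two examples, one with an amenable action and one with
an invariant measure.

\section{Preliminaries}
Groups are countable and representations are unitary, unless we say otherwise.
The commutator subgroup of $G$ is written $D(G)$.
Let $\Gamma$ act on a Cantor set $X$. The action is a \emph{subshift} if the
translates of some finite clopen partition separate the points of $X$.
It is \emph{free} if no $\gamma\neq1$ fixes a point.

\begin{df}
The \emph{topological full group} $[[\Gamma,X]]$ consists of the homeomorphisms
of $X$ which agree near each point with an element of $\Gamma$.
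Suppose that disjoint nonempty clopen sets $U_1,\dots,U_r$ are identified with
one another by homeomorphisms that are locally given by elements of $\Gamma$.
Permuting them embeds $\Sym(r)$ in $[[\Gamma,X]]$.
For $r=3$ we call the element $(U_1,U_2,U_3)$ a \emph{$3$-cycle}.
The subgroup generated by all $3$-cycles is the \emph{alternating full group}
$A(\Gamma,X)$ of \cite{N1}.
\end{df}
The group $A(\Gamma,X)$ is normal in $[[\Gamma,X]]$ and is contained in
$D([[\Gamma,X]])$. We will use two elementary remarks.
\begin{itemize}
\item[(R1)] Every $3$-cycle is a product of $3$-cycles whose pieces are
arbitrarily small and are identified by single elements of $\Gamma$.
\item[(R2)] If $U_1,U_2,U_3,W_1,W_2$ are disjoint and identified, then the three
elements $(U_i,W_1,W_2)$ generate $\Alt(5)$, which contains $(U_1,U_2,U_3)$.
\end{itemize}
For clopen sets we write $U\approx W$ if there is a homeomorphism
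$U\to W$ that is locally given by elements of $\Gamma$. We write $U\preceq W$ if
$U\approx W'$ for some clopen $W'\subset W$. The action is \emph{purely infinite}
if every nonempty clopen set $U$ contains disjoint clopen sets $U_0,U_1$ with
$U\preceq U_0$ and $U\preceq U_1$.

\begin{thm}[{\cite[Theorem 1.1]{N1}}, {\cite[Theorem 4.16]{M2}}]\label{simple}
Let $\Gamma$ act minimally on a Cantor set $X$.
\begin{enumerate}
\item The group $A(\Gamma,X)$ is simple.
\item If the action is free and purely infinite, then $D([[\Gamma,X]])$ is simple,
and hence equals $A(\Gamma,X)$.
\end{enumerate}
\end{thm}

A group has \emph{property (T)} if each of its representations with almost
invariant vectors has a nonzero invariant vector.
The following facts can be found in \cite[Chapter 1]{BHV}.
The property passes to quotients, finite products and subgroups of finite index.
A group with property (T) is finitely generated and has finite abelianization,
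and it is not amenable unless it is finite. If $(v_n)$ is a sequence of almost
invariant unit vectors for such a group, then the distance from $v_n$ to the
invariant vectors tends to zero. In particular $\sup_g\|gv_n-v_n\|\to0$.

Given a representation and a subgroup $J$, we denote by $P_J$ the orthogonal
projection onto the $J$-invariant vectors, and we put $\Delta_J=1-P_J$.

\begin{lem}[{cf.\ \cite[Section 6]{FNW}}]\label{proj}
Let $P,P'$ be orthogonal projections, let $\Delta=1-P$ and $\Delta'=1-P'$, and let
$\eta\geq0$. If $P$ and $P'$ commute, or if $\|PP'\|\leq\eta$, then
\[ \Delta\Delta'+\Delta'\Delta\ \geq\ -\eta(\Delta+\Delta'). \]
\end{lem}
\begin{proof}
In the first case the left side is positive. In the second,
$\|P+P'\|\leq1+\|PP'\|$ gives $\Delta+\Delta'\geq1-\eta$, so that
$(\Delta+\Delta')^2\geq(1-\eta)(\Delta+\Delta')$.
The left side equals $(\Delta+\Delta')^2-(\Delta+\Delta')$.
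\end{proof}

\section{A spectral gap}
In this section $\Gamma$ is a group with property (T), $S$ is a finite generating
set of $\Gamma$, and $\Gamma$ acts on a Cantor set $X$.
Let $X_n$ be the disjoint union of $n$ copies of $X$, which we call \emph{layers}.
The group $\Gamma\times\Z_n$ acts on $X_n$, with $\Z_n$ permuting the layers
cyclically. We abbreviate $A(\Gamma\times\Z_n,X_n)$ to $A(X_n)$.

The first step is to replace $\Gamma$ by a group generated by involutions.
The wreath product $\Gamma^3\rtimes\Sym(3)$ acts on $X_3=X\times\{1,2,3\}$. Put
\[ \Lambda\ =\ \{(\gamma_1,\gamma_2,\gamma_3)\sigma:
\gamma_1\gamma_2\gamma_3\in D(\Gamma),\ \sigma\in\Sym(3)\}. \]
Let $\cT$ consist of the transposition $(2\,3)$ and the involutions
$(s,s^{-1},1)(1\,2)$ for $s\in S\cup\{1\}$.
Each $\tau\in\cT$ interchanges two layers of $X_3$ and fixes the third pointwise.

\begin{lem}
The group $\Lambda$ has property (T) and is generated by $\cT$.
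\end{lem}
\begin{proof}
Since $\Gamma/D(\Gamma)$ is finite, $\Lambda$ has finite index in
$\Gamma^3\rtimes\Sym(3)$ and $\Gamma^3$ has finite index in that group as well.
Property (T) is invariant under commensurability \cite[Theorem 1.7.1]{BHV}, so
$\Lambda$ has it.
The group $\langle\cT\rangle$ contains $\Sym(3)$, $(s,s^{-1},1)$ and
$(t,1,t^{-1})$ for $s,t\in S$. Hence it contains $([s,t],1,1)$ and the
$\Gamma$-conjugates of this element, and so all of $D(\Gamma)^3$.
Modulo $D(\Gamma)^3$ the assertion is clear.
\end{proof}
It follows that there is $\kappa\in(0,1]$ such that
\begin{equation}\label{kappa}
\sum_{\tau\in\cT}\Delta_{\langle\tau\rangle}\ \geq\ \kappa
\end{equation}
in every representation of $\Lambda$ without nonzero invariant vectors.

Now take $m\geq5$ and write $X_{3m}=X_3\times\{1,\dots,m\}$.
Two groups act on this space. One is $\Lambda^m$, whose $j$-th factor acts on
$X_3\times\{j\}$. The other is the group $K=C(X_3,\Alt(m))$ of continuous maps,
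acting by $f(y,j)=(y,f(y)j)$. Let $G$ be the group of homeomorphisms they generate.
For $\tau\in\cT$ let $M_\tau=\langle\tau\rangle^m\subset\Lambda^m$, and put
\[ \Delta\ =\ \sum_{\tau\in\cT}\Delta_{M_\tau}. \]

\begin{lem}\label{tensor}
In every representation of $\Lambda^m$ we have $\Delta^2\geq\kappa\Delta$.
\end{lem}
\begin{proof}
Let $E_j$ be the projection onto the vectors fixed by the $j$-th factor.
The $E_j$ commute with $\Lambda^m$ and with each other.
The group $M_\tau$ contains the copy of $\tau$ in the $j$-th factor, so
\eqref{kappa} gives $\Delta\geq\kappa$ on the range of $1-E_j$.
On the range of $E_1E_2\cdots E_m$ we have $\Delta=0$.
Thus the spectrum of $\Delta$ misses the interval $(0,\kappa)$.
\end{proof}

The constant $\kappa$ does not depend on $m$. On the other hand, the projections
$P_K$ and $P_{M_\tau}$ come closer to commuting as $m$ grows. This rests on an
estimate in a finite symmetric group. In $\Sym(2m)$, let $C$ be the subgroup
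$\Alt(\{1,\dots,m\})\times\Alt(\{m+1,\dots,2m\})$, and let $R\cong\Z_2^m$ be
generated by the transpositions $(j,m+j)$.

\begin{lem}\label{schur}
Let $\rho$ be an irreducible representation of $\Sym(2m)$ of dimension $d>1$. Then
\[ \frac1{|R|}\sum_{r\in R}\|P_C\,\rho(r)P_C\|\ \leq\ 4m^{-1/4}. \]
\end{lem}
\begin{proof}
It is classical that $d\geq2m-1$. The range of $P_C$ is the sum of the isotypic
components of the four linear characters of $\Sym(m)\times\Sym(m)$.
Each has multiplicity at most one by Pieri's rule, so $P_C$ has rank at most four.

The group $\Sym(m)\times\Sym(m)$ normalizes $C$. Hence $\|P_C\rho(g)P_C\|$ depends
only on the double coset of $g$, that is, on the number $j$ of points of
$\{1,\dots,m\}$ which $g$ sends out of that set. Call this norm $\psi(j)$.
For a uniformly chosen element of $\Sym(2m)$, respectively of $R$,
the number $j$ has distribution
\[ a(j)=\binom mj^2\Big/\binom{2m}m,\qquad\text{respectively}\qquad
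b(j)=\binom mj\Big/2^m. \]
By the Schur orthogonality relations, the mean over $\Sym(2m)$ of the squared
Hilbert--Schmidt norm of $P_C\rho(g)P_C$ is $(\operatorname{rank}P_C)^2/d$.
Therefore $\sum_ja(j)\psi(j)^2\leq16/(2m-1)$.
Moreover $b(j)^2/a(j)=\binom{2m}m4^{-m}\leq m^{-1/2}$ for $0\leq j\leq m$.
The Cauchy--Schwarz inequality now gives
\[ \Big(\sum_jb(j)\psi(j)\Big)^2\ \leq\
\frac{m+1}{\sqrt m}\cdot\frac{16}{2m-1}\ \leq\ \frac{16}{\sqrt m}. \qedhere \]
\end{proof}

\begin{lem}\label{angle}
Put $\eta=2m^{-1/8}$. In every representation of $G$ and for every $\tau\in\cT$,
\[ \Delta_{M_\tau}\Delta_K+\Delta_K\Delta_{M_\tau}\ \geq\
-\eta(\Delta_{M_\tau}+\Delta_K). \]
\end{lem}
\begin{proof}
Let $\cP$ be a $\tau$-invariant clopen partition of $X_3$ refining the partition
into layers, and let $K_\cP\subset K$ consist of the maps that are constant on its
atoms. As $\cP$ is refined, $P_{K_\cP}$ converges strongly to $P_K$.
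So it is enough to prove the inequality for $K_\cP$.

Suppose that $\tau$ interchanges $k$ pairs of atoms and fixes $l$ atoms pointwise.
Over an interchanged pair there are $2m$ identified clopen subsets of $X_{3m}$,
and over a fixed atom there are $m$. Thus $K_\cP$ and $M_\tau$ lie in a finite group
\[ F\ =\ \Sym(2m)^k\times\Alt(m)^l. \]
Here $K_\cP=C^k\times\Alt(m)^l$, and $M_\tau$ is the diagonal copy of $R$ in
$\Sym(2m)^k$. Every representation of a subgroup of $F$ is contained in the
restriction of a representation of $F$. Hence we need only consider an irreducible
representation $\rho_1\otimes\dots\otimes\rho_k\otimes\rho'$ of $F$.

If all the $\rho_i$ are one-dimensional, then $P_{M_\tau}$ is a scalar and commutes
with $P_{K_\cP}$. If some $\rho_i$ is not, then Lemma \ref{schur} yields
\[ \|P_{M_\tau}P_{K_\cP}\|^2=\|P_{K_\cP}P_{M_\tau}P_{K_\cP}\|
\leq\frac1{|R|}\sum_{r\in R}\|P_C\,\rho_i(r)P_C\|\leq\eta^2. \]
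In both cases Lemma \ref{proj} applies.
\end{proof}

\begin{prop}\label{gap}
Suppose that $m$ is so large that $2m^{-1/8}|\cT|\leq\kappa/2$.
Then $\Delta+\Delta_K\geq\kappa/2$ in every representation of $G$ without nonzero
invariant vectors.
\end{prop}
\begin{proof}
By Lemmas \ref{tensor} and \ref{angle},
\[ (\Delta+\Delta_K)^2\ \geq\
\kappa\Delta+\Delta_K-\eta(\Delta+|\cT|\Delta_K)\ \geq\
\frac\kappa2(\Delta+\Delta_K). \]
So the spectrum of $\Delta+\Delta_K$ misses $(0,\kappa/2)$.
The kernel of this operator consists of $G$-invariant vectors, because $K$ and the
groups $M_\tau$ generate $G$.
\end{proof}

\begin{lem}\label{index}
The group $A(X_{3m})$ is a subgroup of finite index in $G$.
\end{lem}
\begin{proof}
The group $G$ contains the permutations of the layers that lie in $\Alt(m)^3\subset K$
or in $\Sym(3)^m\subset\Lambda^m$, and these generate $\Sym(3m)$.
By conjugation, $G$ contains the $3$-cycle on three copies of any clopen set in any
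three layers. For each $\gamma\in\Gamma$ it also contains the map which acts as $\gamma$
on one given layer and as $\gamma^{-1}$ on another. Using a fourth layer for the
inverses, we can act by prescribed elements of $\Gamma$ on any three layers.
Therefore $G$ contains every $3$-cycle whose pieces lie in three distinct layers and
are identified by single elements.

Now take a $3$-cycle $(U_1,U_2,U_3)$ as in (R1), with each piece inside one layer.
Place copies $W_1,W_2$ of $U_1$ in two layers that contain no $U_i$.
By (R2) the $3$-cycle lies in $G$. Thus $A(X_{3m})\subset G$.

Since $K\subset A(X_{3m})$, the quotient $G/A(X_{3m})$ is generated by the copies of
the involutions $\tau\in\cT$ in the $m$ factors of $\Lambda^m$. The copies of a given
$\tau$ are conjugate under $K$, so they have the same image. Copies in different
factors commute. Hence the quotient is abelian and is generated by finitely many
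involutions.
\end{proof}

Proposition \ref{gap} reduces property (T) to control of the infinite group $K$.
The following condition provides it.

\begin{df}\label{depth}
The action of $\Gamma$ on $X$ has \emph{bounded depth} if there are a finite family
$\cS$ of clopen sets and $c\in\N$ such that every clopen subset of $X$ belongs to a
Boolean algebra generated by $c$ translates of members of $\cS$.
\end{df}
An action of bounded depth is a subshift. In a general subshift the number of
translates needed depends on the clopen set.

\begin{lem}\label{bdd}
If the action has bounded depth, then there are a finite set $K_0\subset K$ and
$N\in\N$ such that every element of $K$ is a product of at most $N$ elements of
$\Lambda^m\cup K_0$.
\end{lem}
\begin{proof}
For $\sigma\in\Alt(m)$, a clopen set $U\subset X$ and $a\in\{1,2,3\}$, let
$\sigma_{U,a}\in K$ take the value $\sigma$ on $U\times\{a\}$ and the value $1$ elsewhere.
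Every element of $K$ is a product of at most $3|\Alt(m)|$ such elements.
Let $K_0$ consist of the $\sigma_{U,a}$ with $U\in\cS\cup\{X\}$. We have
\[ [\sigma_{U,a},\sigma'_{U',a}]=[\sigma,\sigma']_{U\cap U',a},\qquad
\sigma_{X\setminus U,a}=\sigma_{X,a}\,\sigma_{U,a}^{-1}, \]
and $\Alt(m)$ is a finite perfect group. Each clopen set is a disjoint union of at most
$2^c$ sets, each an intersection of $c$ translates of members of $\cS$ or of their
complements. Hence each $\sigma_{U,a}$ is a product of a bounded number of elements
$\sigma'_{\gamma W,a}$ with $W\in\cS\cup\{X\}$ and $\gamma\in\Gamma$.

Finally, choose $\lambda\in\Lambda\cap\Gamma^3$ with $\gamma$ in position $a$,
$\gamma^{-1}$ in a second position and $1$ in the third. Conjugation by
$(\lambda,\dots,\lambda)\in\Lambda^m$ sends $\sigma'_{W,a}$ to $\sigma'_{\gamma W,a}$.
\end{proof}

We can now prove our criterion.

\begin{thm}\label{criterion}
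Let a group $\Gamma$ with property (T) act on a Cantor set $X$ with bounded depth.
Then $A(X_{3m})$ has property (T) for all sufficiently large $m$.
\end{thm}
\begin{proof}
Take $m$ as in Proposition \ref{gap}. By Lemma \ref{index} it suffices to treat $G$.
Let $(v_n)$ be almost invariant unit vectors in a representation of $G$.
Since $\Lambda^m$ has property (T), $\|gv_n-v_n\|$ tends to zero uniformly for
$g\in\Lambda^m$. By Lemma \ref{bdd} it also tends to zero uniformly for $g\in K$.
The vector $P_Kv_n$ lies in the closed convex hull of $Kv_n$, so $\Delta_Kv_n\to0$.
Likewise $\Delta v_n\to0$. By Proposition \ref{gap} there is a nonzero invariant vector.
\end{proof}

\section{Subshifts of bounded depth}
We now construct free minimal actions of bounded depth. Given any Boolean
expression in the coordinates, we record its value at $p\in\Gamma$ in a single coordinate
far away from $p$. The expressions involve the recording coordinates too, so we need a
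height function to keep the definition from being circular.

\begin{df}\label{steep}
A group $\Gamma$ is \emph{steep} if it contains a non-abelian free subgroup and there are
a function $h:\Gamma\to\R$ and a partition $\Gamma=D_1\sqcup\dots\sqcup D_k$ with the
following properties.
\begin{enumerate}
\item For each $\gamma\in\Gamma$, the number
$\nu(\gamma)=\sup_{p\in\Gamma}|h(\gamma p)-h(p)|$ is finite.
\item For each $r>0$ there are $\delta_1,\dots,\delta_k\in\Gamma$ such that
$h(\delta_ip)\geq h(p)+r$ for all $i$ and all $p\in D_i$.
\end{enumerate}
\end{df}
An isometric action on a Gromov hyperbolic space is of \emph{general type} if there are
two loxodromic elements with no common fixed point on the boundary.

\begin{lem}\label{whichsteep}
A finitely generated group is steep in each of the following cases.
\begin{enumerate}
\item It has a steep quotient.
\item It has an action of general type on a hyperbolic space.
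\item It is linear over a field and is not virtually solvable.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Free subgroups lift, and $h$ and the $D_i$ can be pulled back.

(2) A free subgroup exists by ping-pong. Fix a point $o$ and put $h(p)=d(o,po)$, so that
$\nu(\gamma)\leq d(o,\gamma o)$. Let $g_1,g_2$ be loxodromic elements with distinct
repelling points. The Gromov products $(g_1^{-M}o\,|\,g_2^{-N}o)_o$ are bounded for
$M,N\geq0$. By hyperbolicity there is a constant $b$ such that each $p$ admits an
$i\in\{1,2\}$ with $(po\,|\,g_i^{-N}o)_o\leq b$ for all $N\geq0$.
Assign $p$ to $D_i$ for the least such $i$. For $p\in D_i$,
\[ h(g_i^Np)=d(g_i^{-N}o,po)\geq h(p)+d(o,g_i^{-N}o)-2b, \]
and $d(o,g_i^{-N}o)\to\infty$.

(3) A free subgroup exists by the theorem of Tits \cite{T}. We also use a step from its
proof. A finitely generated linear group whose elements have only roots of unity as
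eigenvalues is virtually unipotent. So some $g$ has an eigenvalue $\lambda$ of infinite
order. By \cite[Lemma 4.1]{T}, the field generated by $\lambda$ and the matrix entries
embeds in a local field so that $|\lambda|\neq1$. Inverting $g$ if necessary, assume
$|\lambda|>1$.

Pass to an irreducible subquotient on which $\lambda$ occurs, choose a norm on it, and
let $\ell$ be a functional of norm one with $\ell\circ g=\lambda\ell$.
By irreducibility, each $v\neq0$ has $\ell(\gamma v)\neq0$ for some $\gamma$.
The projective space is compact, so there are $\gamma_1,\dots,\gamma_k$ and $b>0$ with
$\max_i|\ell(\gamma_iv)|\geq b\|v\|$ for all $v$. Fix $v_0\neq0$ and put
$h(p)=\log\|pv_0\|$. Assign $p$ to $D_i$ for the least $i$ with
$|\ell(\gamma_ipv_0)|\geq b\|pv_0\|$. Condition (1) is clear, and for $p\in D_i$ we have
$h(g^N\gamma_ip)\geq h(p)+N\log|\lambda|+\log b$.
\end{proof}

In the next proposition $\Gamma$ acts on its subsets by left translation.

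\begin{prop}\label{store}
Let $\Gamma$ be steep and let $\cB_0$ be a countable family of subsets of $\Gamma$.
Then $\cB_0$ is contained in a countable invariant Boolean algebra $\cB$ of subsets of
$\Gamma$ with the following property. There are a finite family $\cS\subset\cB$ and
$c\in\N$ such that each member of $\cB$ belongs to a Boolean algebra generated by $c$
translates of members of $\cS$.
\end{prop}
\begin{proof}
Let $a,b$ freely generate a subgroup $F$, and choose representatives $t$ of the cosets
$Ft$. Let $E_0$ be the set of all $ft$ such that the reduced word $f\in F$ begins with
$a^{\pm1}$, and let $E_1=\Gamma\setminus E_0$. The sets $b^jE_0$, $j\in\Z$, are pairwise
disjoint, and $a^\epsilon E_\epsilon\subset E_0$ for $\epsilon=0,1$.
Let $h$, $\nu$ and $D_1,\dots,D_k$ be as in Definition \ref{steep}.
We may assume that $\cB_0$ is an invariant Boolean algebra containing $E_0$ and the $D_i$.

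Enumerate as $w_1,w_2,\dots$ all Boolean expressions in the members of $\cB_0$ and the
translates $\gamma A$ of an unknown set $A\subset\Gamma$.
For each $n$ there is a finite nonempty set $W_n\subset\Gamma$ such that the truth of
$p\in w_n(A)$ depends only on $p$ and $A\cap W_np$.

Choose distinct integers $j(n,i,\epsilon)$ for $n\in\N$, $1\leq i\leq k$ and
$\epsilon\in\{0,1\}$, and put $c_{n,i,\epsilon}=b^{j(n,i,\epsilon)}a^\epsilon$.
Then choose $\delta_{n,i}\in\Gamma$ such that
\[ h(\delta_{n,i}p)\ \geq\ h(p)+1+\max_{\omega\in W_n}\nu(\omega)
+\max_\epsilon\nu(c_{n,i,\epsilon})\qquad(p\in D_i). \]
Define
\[ \gamma_{n,i,\epsilon}=c_{n,i,\epsilon}\delta_{n,i},\qquad
Q_{n,i,\epsilon}=D_i\cap\delta_{n,i}^{-1}E_\epsilon. \]
For each $n$ the $2k$ sets $Q_{n,i,\epsilon}$ partition $\Gamma$.
The sets $\gamma_{n,i,\epsilon}Q_{n,i,\epsilon}$ are pairwise disjoint as
$(n,i,\epsilon)$ ranges over all triples, because they lie in the sets
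$b^{j(n,i,\epsilon)}E_0$. Furthermore,
\begin{equation}\label{height}
h(\gamma_{n,i,\epsilon}p)\ \geq\ h(\omega p)+1
\qquad(p\in Q_{n,i,\epsilon},\ \omega\in W_n).
\end{equation}

Consider the following system of conditions on $A$:
\begin{equation}\label{system}
\gamma_{n,i,\epsilon}p\in A\iff p\in w_n(A)
\qquad(\text{all }n,i,\epsilon\text{ and }p\in Q_{n,i,\epsilon}).
\end{equation}
By disjointness, each point of $\Gamma$ occurs on the left side of at most one condition.
By \eqref{height}, the right side of that condition depends only on whether certain
points of smaller height lie in $A$. So any finite set of conditions can be satisfied:
decide the points on their left sides in order of increasing height, and leave all other
points out of $A$. Each condition defines a closed subset of the compact space
$\{0,1\}^\Gamma$. Hence \eqref{system} has a solution $A$.

Let $\cB=\{w_n(A):n\in\N\}$. This is a countable invariant Boolean algebra containing
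$\cB_0$ and $A$. By \eqref{system},
\[ w_n(A)\ =\ \bigsqcup_{i,\epsilon}\
D_i\cap\delta_{n,i}^{-1}E_\epsilon\cap\gamma_{n,i,\epsilon}^{-1}A. \]
Thus we can take $\cS=\{D_1,\dots,D_k,E_0,E_1,A\}$ and $c=6k$.
\end{proof}

Since $\cB_0$ is arbitrary, we can build further properties into the action.

\begin{prop}\label{extension}
Let a steep group $\Gamma$ act minimally on a compact metrizable space $Z$.
Then $Z$ is a factor of an action on a Cantor set $X$ which is free, minimal,
purely infinite and of bounded depth. Moreover $X$ is a disjoint union of two clopen sets,
each of which is equivalent to $X$ under $\approx$.
\end{prop}
\begin{proof}
We put the following subsets of $\Gamma$ into $\cB_0$.

(a) Fix $z\in Z$. For $f$ in a countable dense subset of $C(Z,\R)$ and for rational
numbers $r$, take the sets $\{p:f(pz)<r\}$.

(b) For each $\gamma\neq1$, take a partition of $\Gamma$ into three sets $C$ with
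$\gamma C\cap C=\emptyset$. It exists because the orbits of left multiplication by
$\gamma$ are lines or cycles of length at least two.

(c) As $\Gamma$ contains a non-abelian free group, it has a partition into two sets, each
equidecomposable with $\Gamma$. Take all the pieces involved.

(d) For each finite nonempty $F\subset\Gamma$, choose a maximal set $S_F\subset\Gamma$ whose
translates $\gamma S_F$, $\gamma\in F$, are pairwise disjoint. By maximality,
$\Gamma=F^{-1}FS_F$ is covered by finitely many translates of $S_F$, say $n$.
In the semigroup of equidecomposability types, (c) gives
$n[\Gamma]=[\Gamma]\leq n[S_F]\leq n[\Gamma]$. The Banach--Schr\"oder--Bernstein theorem and
the cancellation law \cite[Chapters 3 and 8]{W} imply $[S_F]=[\Gamma]$.
Take all the pieces of an equidecomposition of $\Gamma$ with $S_F$.

Let $\cB$ be given by Proposition \ref{store}, let $\Omega$ be its Stone space, and let
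$X\subset\Omega$ be a minimal nonempty closed invariant set.
Every clopen subset of $X$ is the trace of a member of $\cB$, and every Boolean identity
among translates of members of $\cB$ holds for their traces.
Hence the action on $X$ has bounded depth. It is free by (b). So $X$ is infinite, and being
minimal it is a Cantor set. By (a), the map $p\mapsto pz$ extends to a continuous equivariant
map $\Omega\to Z$, whose restriction to $X$ is onto because $Z$ is minimal.
The last assertion follows from (c).

It remains to prove pure infiniteness. Let $U\subset X$ be a nonempty clopen set.
By minimality there is a finite set $F\subset\Gamma$ such that each $x\in X$ has
$\gamma x\in U$ for some $\gamma\in F$. Let $U'\subset X$ be the trace of $S_F$, and send each
$x\in U'$ to $\gamma x$ for the first such $\gamma$. This map is injective, since the sets
$\gamma U'$ are disjoint. By (d) we get $X\approx U'\preceq U$.
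As $X$ contains two disjoint copies of $X$, the set $U$ contains two disjoint copies of $U$.
\end{proof}

We come to the main result.

\begin{thm}\label{main}
Let $\Gamma$ be a steep group with property (T). For example, $\Gamma$ may be any group with
property (T) that has an infinite linear quotient or an action of general type on a
hyperbolic space. Then every minimal action of $\Gamma$ on a compact metrizable space is a
factor of a free minimal subshift $X$ such that $D([[\Gamma,X]])$ is an infinite simple group
with property (T).
\end{thm}
\begin{proof}
An infinite group with property (T) is not virtually solvable, so the examples are steep by
Lemma \ref{whichsteep}. Let $X$ be given by Proposition \ref{extension}.
It is a subshift, because it has bounded depth.
By Theorem \ref{simple}, $D([[\Gamma,X]])$ is simple and equals $A(\Gamma,X)$, which is clearly
infinite.

Applying the last assertion of Proposition \ref{extension} repeatedly, we can partition $X$
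into $n$ copies of $X$ for any $n$. This gives a homeomorphism $X_n\to X$ which on each layer
is locally given by elements of $\Gamma$. It conjugates $A(X_n)$ to $A(\Gamma,X)$.
Take $n=3m$ with $m$ large, and apply Theorem \ref{criterion}.
\end{proof}

\section{Products}
Throughout this section $(\Gamma,X)$ is a system constructed in the proof of
Theorem \ref{main}, and $G_0=A(\Gamma,X)=D([[\Gamma,X]])$.
Let $H$ be a finitely generated group acting freely and minimally on a Cantor set $Y$.
The action of $H\times\Gamma$ on $Y\times X$ is free and minimal. It is purely infinite,
because every clopen set is a finite disjoint union of rectangles. By Theorem \ref{simple},
\[ G_1\ =\ D([[H\times\Gamma,Y\times X]])\ =\ A(H\times\Gamma,Y\times X) \]
is simple. We will determine when $G_1$ has property (T).

There are two embeddings $s_0,s_1:X\to X$, locally given by elements of $\Gamma$, whose images
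partition $X$. For a nonempty binary word $w=w_1\dots w_r$, we call
$C_w=s_{w_1}\cdots s_{w_r}(X)$ a \emph{cylinder of length $r$}.
Through $s_0$ and $s_1$, Thompson's group $V$ acts on $X$ by elements of $[[\Gamma,X]]$.
These lie in $G_0$, since $V$ is perfect. The group $V$ is transitive on cylinders, and on
ordered pairs of disjoint cylinders whose union is not $X$.

For $h\in H$ and a clopen set $C\subset X$, let $h_C$ act as $h\times\operatorname{id}$ on
$Y\times C$ and trivially elsewhere. For $g\in G_0$ and a clopen set $U\subset Y$, let $g_U$ act
as $\operatorname{id}\times g$ on $U\times X$ and trivially elsewhere.
In the next two lemmas we assume that $Y$ is a subshift, and we fix a clopen partition $\cP$ of
$Y$ whose translates separate points. The group
\[ L\ =\ \langle g_U:g\in G_0,\ U\in\cP\rangle\ \cong\ G_0^{\cP} \]
has property (T). It contains the elements $g_Y$, and hence a copy of $V$ which permutes the
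elements $h_C$ by conjugation.

\begin{lem}\label{generate}
The group $G_1$ is generated by $L$ and the elements $h_C$, where $h\in H$ and $C$ is a cylinder.
\end{lem}
\begin{proof}
Let $N$ be the group they generate. We have $L\subset G_1$, since $G_0$ is generated by
$3$-cycles. For fixed $h$, the elements $h_C$ are conjugate under $V$, so they are congruent
modulo $G_1$. As $h_{C_0}=h_{C_{00}}h_{C_{01}}$, they lie in $G_1$. Thus $N\subset G_1$.

Conjugation by $h_X=h_{C_0}h_{C_1}\in N$ sends $g_U$ to $g_{hU}$. We also have
$[g_U,g'_{U'}]=[g,g']_{U\cap U'}$, and $G_0$ is perfect.
Hence $g_U\in N$ for every clopen set $U\subset Y$.

By (R1) it remains to treat a $3$-cycle with pieces $h_iU\times\gamma_iW$, $i=1,2,3$, where $W$ is
as small as we like. We may assume that each $\gamma_iW$ lies in a cylinder $C^{(i)}$ of length
three. By minimality we may also assume that there are translates $W_1,W_2$ of $W$ lying in two
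further, distinct cylinders of length three. The $3$-cycle
$(U\times\gamma_iW,\,U\times W_1,\,U\times W_2)$ has the form $g_U$. Its conjugate by
$(h_i)_{C^{(i)}}$ is $(h_iU\times\gamma_iW,\,U\times W_1,\,U\times W_2)$.
We conclude by (R2).
\end{proof}

Consider a representation of $G_1$, and let $\cH$ be the space of $L$-invariant vectors.
For $h\in H$, define an operator on $\cH$ by $T_hu=P_Lh_Cu$, where $C$ is a cylinder.
It does not depend on $C$, because $V\subset L$.

\begin{lem}\label{idem}
The operators $T_h$, $h\in H$, are commuting orthogonal projections.
\end{lem}
\begin{proof}
Fix $h\in H$ and $u\in\cH$. Let $C'$ be a cylinder of length three, and choose pairwise disjoint
cylinders $B_1,B_2,\dots\subset C'$. By the transitivity of $V$, the inner product
$\langle h_Bu,h_{B'}u\rangle$ has the same value for all ordered pairs of disjoint cylinders
$B,B'$ of length at least two. It follows that the averages $\frac1n\sum_{j\leq n}h_{B_j}u$
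converge in norm to a vector $u'$. It also follows that the averages formed in two different
cylinders of length three differ by $O(n^{-1/2})$. So $u'$ does not depend on $C'$ or on the $B_j$.

If $g\in G_0$ is the identity on $C'$, then each $g_U$ commutes with the $h_{B_j}$. For $U\in\cP$
it also fixes $u$, and so it fixes $u'$. By (R1), $G_0$ is generated by elements which are the
identity on some cylinder of length three. Hence $u'\in\cH$, and therefore $u'=P_Lu'=T_hu$.

Now let $h'\in H$, and let $C\neq C'$ be another cylinder of length three.
By the transitivity of $V$ we have $P_Lh'_Ch_{C'}u=P_Lh'_Ch_{B_j}u$ for all $j$.
Averaging over $j$ gives
\[ P_Lh'_Ch_{C'}u\ =\ P_Lh'_Cu'\ =\ T_{h'}T_hu. \]
By transitivity again, this holds for all disjoint cylinders $C,C'$ with $C\cup C'\neq X$.
Since $h'_C$ and $h_{C'}$ commute, so do $T_{h'}$ and $T_h$. Taking $h'=h$, $C=C_{00}$ and
$C'=C_{01}$, we obtain $T_h=T_h^2$. An idempotent contraction is an orthogonal projection.
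\end{proof}

\begin{thm}\label{product}
The simple group $D([[H\times\Gamma,Y\times X]])$ has property (T) if and only if $Y$ is a subshift.
\end{thm}
\begin{proof}
Suppose that $Y$ is a subshift, and let $S$ be a finite generating set of $H$.
Take a representation of $G_1$ with almost invariant vectors. Since $L$ has property (T), there is a
unit vector $v\in\cH$ with $\|s_{C_0}v-v\|<1/|S|$ for all $s\in S$. Then $\|T_sv-v\|<1/|S|$.
By Lemma \ref{idem}, the vector $u=\prod_{s\in S}T_sv$ is nonzero and satisfies $T_su=u$ for all
$s\in S$. For every cylinder $C$, the equality $P_Ls_Cu=u$ forces $s_Cu=u$, because $s_C$ is unitary.
By Lemma \ref{generate}, $u$ is $G_1$-invariant.

For the converse we follow \cite[Theorem 5.4]{M1}. If $G_1$ has property (T), it has a finite symmetric
generating set. There are clopen partitions $\cP$ of $Y$ and $\cP'$ of $X$ such that each generator
agrees with a single element of $H\times\Gamma$ on each atom of $\cP\times\cP'$.
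Suppose that the translates of $\cP$ do not separate two points $y\neq y'$, and let $x\in X$.
By induction on word length, each element of $G_1$ moves $(y,x)$ and $(y',x)$ by the same element of
$H\times\Gamma$. But a suitable $g_U$ moves the first point and fixes the second.
This contradicts freeness.
\end{proof}

The case $H=\Z$ gives a counterpart of Matui's characterization of finite generation.

\begin{cor}
There is a free minimal subshift $X$ over $\SL(3,\Z)$ with the following property.
A minimal homeomorphism $\phi$ of a Cantor set $Y$ is conjugate to a subshift if and only if
$D([[\Z\times\SL(3,\Z),Y\times X]])$ has property (T).
\end{cor}

\begin{cor}
Every countable group embeds in an infinite simple group with property (T) which is the commutator
subgroup of the topological full group of a free minimal subshift.
There are continuum many isomorphism classes of such groups.
\end{cor}
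\begin{proof}
Embed the given group in an infinite finitely generated group $H$. By \cite{GJS}, $H$ has a nonempty free
subshift, and hence a free minimal subshift $Y$. The map $h\mapsto h_X$ embeds $H$ in $G_1$, by
Lemma \ref{generate}. For the second assertion, recall that there are continuum many isomorphism classes
of finitely generated groups, while a countable group has only countably many finitely generated subgroups.
\end{proof}

\section{Examples}
\begin{exm}
Let $\Gamma=\SL(3,\Z)$, which has property (T). Here the data of Definition \ref{steep} are explicit.
Fix $v\in\Z^3\setminus\{0\}$ and put $h(p)=\log\|pv\|_\infty$. Assign $p$ to $D_i$ if the $i$-th coordinate is
the first one of largest absolute value in $pv$. The elementary matrix which adds $N$ times the $i$-th
coordinate to another coordinate raises $h$ by at least $\log(N-1)$ on $D_i$.

Let $Z$ be a minimal closed invariant subset of the manifold of full flags in $\R^3$. The action on $Z$ is
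topologically amenable, because the stabilizer of a flag in $\SL(3,\R)$ is solvable. Amenability of actions
passes to extensions. So Theorem \ref{main} gives a free minimal subshift $X$ over $\SL(3,\Z)$ for which the
\emph{action} is amenable, although the infinite simple group $D([[\Gamma,X]])$ has property (T).
\end{exm}

\begin{exm}
The systems above are purely infinite, so they carry no invariant probability measure.
Theorem \ref{criterion} also has measure-preserving instances, if we give up freeness.
The group below is modelled on the tame automorphism groups of Caprace and Kassabov \cite{CK}, and the proof
of its property (T) is that of \cite{EJ}.

Let $p\geq11$ be a prime and let $X=(\F_p^\Z)^4$. We write points as $(x_1,x_2,x_3,x_4)$, with indices modulo
four. On $\F_p^\Z$, let $t$ be the shift and let $e$ be the linear map which keeps the coordinate at $0$ and
sets the others to zero. Let $N_i$ be the group of maps which replace $x_i$ by $x_i+rx_{i+1}$, where $r$ is in the
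$\F_p$-span of $1,t,t^{-1},e$. We enlarge $N_1$ by the maps
\[ x_1(0)\ \mapsto\ x_1(0)+a+b\,x_2(0)x_3(0)\qquad(a,b\in\F_p). \]
Each $N_i$ is a finite elementary abelian $p$-group. The group $\Gamma=\langle N_1,\dots,N_4\rangle$ preserves
the Haar measure of $X$.

We check that $\Gamma$ has property (T). An element of $N_i$ adds to $x_i$ a function of the other $x_j$ which
is affine in each of them separately. For $i\neq j$ we may assume, after interchanging $i$ and $j$, that the
functions used by $N_j$ do not involve $x_i$. Then the commutator of elements of $N_i$ and $N_j$ adds to $x_i$ a
function that involves neither $x_i$ nor $x_j$. So it is central in the finite group $\langle N_i,N_j\rangle$.
In an irreducible representation $\rho$ of this group, let $N'\subset N_j$ be the subgroup of elements $g$ such
that $\rho(g)$ commutes with $\rho(N_i)$. If $N'=N_j$, then $P_{N_i}$ and $P_{N_j}$ commute. Otherwise, since
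commutators act as scalars, $P_{N_i}\rho(g)P_{N_i}=0$ for $g\in N_j\setminus N'$, and so
$\|P_{N_j}P_{N_i}\|^2\leq1/p$. By Lemma \ref{proj}, the operator $\Delta=\sum_i\Delta_{N_i}$ satisfies
\[ \Delta^2\ \geq\ (1-3p^{-1/2})\Delta \]
in every representation of $\Gamma$. The constant is positive, which proves property (T).

Next we check that the action has bounded depth. Taking commutators, we see that $\Gamma$ contains the maps
$x_i\mapsto x_i+rx_j$ for all $i\neq j$ and all $r$ in the ring generated by $t^{\pm1}$ and $e$.
Hence it contains every linear map of determinant one on a finite set of the coordinates $x_i(k)$.
In particular it contains the even finitary permutations of the coordinates. So it contains $y\mapsto y+1$ and
$y\mapsto y+y'y''$ for all distinct coordinates $y,y',y''$.
Let $f$ be a monomial not involving the coordinates $y$ and $z$, and let $y'\neq y,z$.
The commutator of $y\mapsto y+zy'$ and $z\mapsto z+f$ is $y\mapsto y\pm fy'$.
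By induction on the degree, $\Gamma$ contains $y\mapsto y+f$ for every function $f$ of finitely many coordinates
other than $y$. Given a clopen set $U$, choose a coordinate $y$ on which $U$ does not depend, and let $\gamma$ be
the map $y\mapsto y+1_U$. Then
\[ U\ =\ \bigcup_{a\in\F_p}\{y=a\}\cap\gamma^{-1}\{y=a+1\}. \]
This is a Boolean combination of $2p$ translates of the sets $\{x_1(0)=a\}$, as required.

The action is minimal, since $\Gamma$ contains all finitely supported translations.
By Theorems \ref{simple} and \ref{criterion}, for large $m$ the alternating full group of the minimal subshift
$(\Gamma\times\Z_{3m},X_{3m})$ is an infinite simple group with property (T). It preserves a probability measure.
\end{exm}

Three questions remain open here. We do not know whether Theorem \ref{main} holds for every infinite group with
property (T), whether a \emph{free} minimal subshift with the same conclusion can have an invariant probability
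measure, or whether any of the simple groups constructed above is finitely presented.

\end{document}
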